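\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\def\co{\colon\thinspace}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\so}{\mathfrak{so}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Obstructions for simply connected souls]{\bf Obstructions to nonnegative curvature\\ for simply connected souls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that on certain simply connected manifolds the converse to the soul theorem fails for every Riemannian metric. If $k\ge3$ and $m$ is large, then for any metric on $CP^m\times CP^m$ infinitely many rank $k$ vector bundles are not normal bundles of a soul with that metric. The obstruction is uniform over souls of bounded geometry, and it requires no bound on the ambient manifold.
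\end{abstract}
\maketitle

\section{Introduction}

The soul theorem of Cheeger and Gromoll~\cite{CG} presents every complete open manifold of nonnegative sectional curvature as the normal bundle of a closed totally geodesic submanifold, its soul. The converse problem starts from a closed nonnegatively curved manifold $(B,g)$ and a vector bundle $\xi$ over it. We say that $\xi$ is {\it realized over $g$} if there is an isometry of $(B,g)$ onto a soul of some complete open nonnegatively curved manifold that pulls the normal bundle back to $\xi$. One would like to know which bundles are realized.

When $\pi_1(B)$ is infinite there are obstructions. They were found by \"Ozaydin and Walschap~\cite{OW} for flat souls and by Belegradek and Kapovitch~\cite{BK1,BK2} in general, and they come from a torus factor in a finite cover. The simply connected case, singled out in~\cite{BK1} (see also~\cite{Zil}), has mostly been approached through constructions~\cite{Che,Ri,GZ,GAZ,Shen}. There are also finiteness theorems for normal bundles~\cite{GW,BK3}, but they assume a lower volume bound or an upper curvature bound on the ambient manifold. Such a bound already excludes almost all homogeneous plane bundles over $S^2$.

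We give an obstruction over simply connected manifolds that applies to every metric on the soul and assumes nothing about the ambient metric beyond nonnegative curvature. We know of no earlier obstruction of this kind.

\begin{thm}\label{intro: every}
For each $k\ge3$ there is $m(k)$ with the following property. If $m\ge m(k)$ and $g$ is any Riemannian metric on $CP^m\times CP^m$, then infinitely many rank $k$ vector bundles over $CP^m\times CP^m$ are not realized over $g$.
\end{thm}

The condition on the rank is sharp, since bundles of rank at most two over $CP^m\times CP^m$ are homogeneous and hence are realized over the standard metric.

The bundles can be chosen before the metric. Moreover, the result holds for their total spaces, where the soul need not be the zero section and need not even be diffeomorphic to the base.

\begin{thm}\label{intro: total}
Let $k\ge3$ and $m\ge m(k)$. There is a sequence of pairwise nonisomorphic rank $k$ vector bundles over $CP^m\times CP^m$ such that, for each $D$, only finitely many of their total spaces admit a complete nonnegatively curved metric whose soul $S$ satisfies
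$$\sec(S)\le1,\qquad |\nabla R_S|\le1,\qquad \operatorname{diam}(S)\le D.$$
\end{thm}

The three bounds are intrinsic to $S$, and after rescaling every soul satisfies them for some $D$.

Both theorems follow from a more precise one, which says that the characteristic classes of realized bundles are arithmetically sparse. Put $l=[k/2]$. For an oriented rank $k$ bundle, let $c_1,\dots,c_l$ stand for the Pontrjagin classes $p_1,\dots,p_l$ if $k$ is odd, and for $p_1,\dots,p_{l-1}$ and the Euler class if $k$ is even. Let $\delta\in\{1,2\}$, with $\delta=1$ if $k\equiv2\pmod4$, and write $\deg c_j=2\delta d_j$. Given $x\in H^{2\delta}(B)$ and $a\in\Q^l$, we say that a bundle has {\it type} $(x,a)$ if $c_j=a_jx^{d_j}$ in rational cohomology for all $j$. Our assumption on the base is the following.

\medskip
\begin{itemize}
\item[$(*_m)$] $B$ is a closed connected smooth manifold, $x_1,x_2\in H^{2\delta}(B,\Z)$, and there is a map $\phi\co CP^m\times CP^m\to B$ such that $\phi^*x_1$ and $\phi^*x_2$ are coprime as rational polynomials in the two generators of $H^2(CP^m\times CP^m)$.
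\end{itemize}
\medskip

Besides $CP^m\times CP^m$, this holds for $HP^m\times HP^m$, for the Grassmannian of complex $2$-planes in $\C^{2m+2}$, and for the product of any of these with a closed connected manifold.

\begin{thm}\label{intro: thin}
Let $k\ge3$ and $m\ge m(k)$, and assume $(*_m)$. Let $\mathcal G$ be a set of smooth metrics on $B$ that is precompact in the space of $C^2$ Riemannian metrics. Then for every $x\in\Z x_1+\Z x_2$ outside finitely many lines, the set of $a\in\Q^l$ such that some bundle of type $(x,a)$ is realized over some $g\in\mathcal G$ is thin.
\end{thm}

Thin sets are the exceptional sets in Hilbert's irreducibility theorem, and they have density zero in $\Z^l$ (see section~\ref{sec: bundles}). On the other hand, bundles of type $(x,a)$ exist for all $a$ in a sublattice of finite index. For example, when $k=3$ the proof shows that the numbers $a$ for which $p_1=ax^{d_1}$ is realized lie in finitely many classes modulo rational squares. One cannot replace ``thin'' by ``finite'', because for the standard metric on $CP^m\times CP^m$ the homogeneous bundles realize all perfect squares.

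We stress what is not proved. The theorems do not produce a single bundle over a simply connected base whose total space has no nonnegatively curved metric at all. They leave open the possibility that the bundles in Theorem~\ref{intro: total} carry such metrics, with souls that degenerate along the sequence. They also say nothing about spheres, since the proof needs long cup products.

The geometric input is an inequality of Tapp~\cite{Tapp} between the curvature of the normal connection and the curvature of planes normal to the soul. Bundles with large characteristic classes have large normal curvature. We normalize the two curvatures and show that their orbits under $SO(k)$ converge uniformly. The structure group then reduces wherever the limit orbit is not a point. The main task is to control the remaining set. We place it in a level set of a semiconvex function, and deduce that it cannot support high powers of both $x_1$ and $x_2$. So the structure groups reduce over one fixed, cohomologically large subset of $B$. This forces a certain polynomial, whose coefficients depend on $a$, to have a root in a fixed number field.

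Section~\ref{sec: large} studies sequences of souls with large normal curvature, and section~\ref{sec: exceptional} describes the set where no reduction is visible. The resulting obstruction is stated in section~\ref{sec: basic}. Section~\ref{sec: bundles} produces bundles and shows that few of them reduce. The three theorems are proved in section~\ref{sec: proofs}.

\section{Souls with large normal curvature}\label{sec: large}

Let $k\ge3$ and $G=SO(k)$. We identify $\so(k)$ with $\Lambda^2\R^k$ and write $\Gamma$ for the set of unit decomposable bivectors. Let $\mathcal C$ be the space of algebraic curvature tensors on $\R^k$. We view $h\in\mathcal C$ as a function on $\Gamma$, namely its sectional curvature, and set $|h|=\max_\Gamma|h(\sigma)|$. The $G$-fixed elements of $\mathcal C$ are the constant functions. We call them {\it scalar}.

Let $S$ be a soul of codimension $k$, let $\Omega$ be the curvature of its normal connection, and let $f(\sigma)$ be $\frac23$ times the ambient sectional curvature of a normal plane $\sigma$. Let $\sigma$ be parallel along a unit speed geodesic $\gamma$ in $S$, and let $J_\sigma$ be the vector field dual to $\langle\Omega(\gamma',\cdot),\sigma\rangle$. Primes denote covariant derivatives along $\gamma$. Using Perelman's theorem~\cite{Per}, Tapp proved that
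$$4\langle R(\gamma',Y)Y,\gamma'\rangle-4\langle J_\sigma',Y\rangle+|J_\sigma|^2+f(\sigma)''\ge0$$
for all $Y$ tangent to $S$ (see the proof of Theorem~A in~\cite[\S4]{Tapp}). If $\sec(S)\le1$, the choice $Y=J_\sigma'/2$ gives
\begin{equation}\label{soul}
f(\sigma)''\ge|J_\sigma'|^2-|J_\sigma|^2.
\end{equation}
This is all we use about the ambient manifold.

\medskip
{\it Standing assumptions for sections~\ref{sec: large} and~\ref{sec: exceptional}.} $B$ is a closed connected $n$-manifold. The smooth metrics $g_i$ on $B$ satisfy $0\le\sec\le1$ and converge in $C^2$ to a Riemannian metric $g$. The oriented rank $k$ bundle $\xi_i$ is realized over $g_i$, with curvatures $\Omega_i$ and $f_i$, and $\max|\Omega_i|\to\infty$. The letters $c,C$ denote positive constants independent of $i$.
\medskip

Subtract a constant from $f_i$ so that it vanishes on some normal plane. Put
$$\lambda_i=\max\{\max|\Omega_i|,\ \max|f_i|^{1/2}\},\qquad \rho_i=\Omega_i/\lambda_i,\qquad h_i=f_i/\lambda_i^2.$$
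Then $\lambda_i\to\infty$ and
\begin{equation}\label{normal}
\max\{\max|\rho_i|,\ \max|h_i|\}=1.
\end{equation}
By homogeneity, \eqref{soul} holds for $h_i$ and $J_i=\rho_i(\gamma',\cdot)$. Let $F_i=\sum_{a<b}h_i(e_a\wedge e_b)$, where $e_a$ is an orthonormal frame of $\xi_i$. This is a function on $B$, and
\begin{equation}\label{trace}
F_i''\ge|J_i'|^2-|J_i|^2.
\end{equation}

\begin{lem}\label{estimates}
We have $|Dh_i|\le C$, and $\int(|h_i''|+|J_i'|^2)\le C$ on every geodesic segment of unit length. Moreover,
\begin{equation}\label{laplace}
\Delta F_i\ge c|D\rho_i|^2-C|\rho_i|^2.
\end{equation}
\end{lem}
\begin{proof}
Along a complete geodesic the function $h_i(\sigma)$ is bounded by $1$ and its second derivative is at least $-C$. Hence its first derivative is bounded, and so is the integral of $|h_i(\sigma)''|$ over a unit interval. By~\eqref{soul} the integral of $|\langle J_i',\sigma\rangle|^2$ is bounded as well. Finitely many $\sigma$ suffice to determine a curvature tensor or a bivector, so the first two claims follow.

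If $(D_X\rho)(X,\cdot)=0$ for all $X$, then the tensor $D\rho$ is alternating, and it vanishes by the Bianchi identity. So on tensors satisfying that identity, the average of $|(D_X\rho)(X,\cdot)|^2$ over unit vectors $X$ is a positive definite form. Now average~\eqref{trace} over all directions.
\end{proof}

In particular, $J_i$ is uniformly $\frac12$-H\"older along geodesics, in parallel frames.

Let $\mathcal W=\mathcal C\oplus\operatorname{Sym}^2\so(k)$. For an orthonormal basis $X_a$ of $T_pB$ put $Q_i=\sum_{a<b}\rho_i(X_a,X_b)\otimes\rho_i(X_a,X_b)$. The pair $(h_i,Q_i)$ is a section of the bundle with fiber $\mathcal W$ associated with $\xi_i$. Taking orbits gives a map $\Theta_i\co B\to\mathcal W/G$.

\begin{lem}\label{orbits}
A subsequence of $\Theta_i$ converges uniformly to a continuous map $\Theta\co B\to\mathcal W/G$.
\end{lem}
\begin{proof}
Integrate~\eqref{laplace} against a cutoff function and use $|\nabla F_i|\le C$. This bounds the integral of $|D\rho_i|^2$ over any ball of radius $t\le1$ by $Ct^{n-1}$. If $P$ is an invariant polynomial on $\mathcal W$, then $|\nabla(P\circ\Theta_i)|\le C(1+|D\rho_i|)$. By Morrey's theorem~\cite[Theorem~7.19]{GT} the functions $P\circ\Theta_i$ are uniformly $\frac12$-H\"older. Finitely many invariant polynomials embed $\mathcal W/G$ in a Euclidean space, so the Arzel\`a--Ascoli theorem applies.
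\end{proof}

We pass to this subsequence. Then $F_i$ and $|\rho_i|=(\operatorname{tr}Q_i)^{1/2}$ converge uniformly to continuous functions, which we call $F$ and $u$.

The connections themselves need not converge, but their large curvature forces everything to commute in the limit. A similar phenomenon is familiar in gauge theory~\cite{Tau}. In the next lemma a dot denotes the action of the values of $\rho_i$ on $\mathcal C$. No tangent indices are contracted.

\begin{lem}\label{commute}
As $i\to\infty$, the following hold.
\begin{enumerate}[(i)]
\item All brackets $[\rho_i(X,Y),\rho_i(X',Y')]$ with unit arguments tend to zero uniformly.
\item $\rho_i\cdot h_i\to0$ uniformly.
\item $\int_B|\rho_i\cdot Dh_i|\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
We first describe a blow-up. Take any points $p_i\in B$ and orthonormal frames at them, and pass to a subsequence along which $\rho_i(p_i)$ converges to an $\so(k)$-valued $2$-form $\rho$ on $\R^n$. Put $\epsilon_i=\lambda_i^{-1/2}$ and $E_i(\eta)=\exp_{p_i}(\epsilon_i\eta)$. Trivialize $E_i^*\xi_i$ by radial parallel transport. The connection form is then
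$$A_i(\eta)(v)=\int_0^1t\,(E_i^*\Omega_i)_{t\eta}(\eta,v)\,dt.$$
Here $\epsilon_i^2\Omega_i=\rho_i$, and the integrand involves only $J_i$ along a radial geodesic. By the H\"older bound, $A_i$ converges uniformly on compact sets to $A(\eta)(v)=\frac12\rho(\eta,v)$. In these coordinates geodesic segments converge in $C^1$ to straight segments. So parallel transport along the segment from $E_i(\eta)$ to $E_i(\eta')$ converges, locally uniformly, to
$$P(\eta,\eta')=\exp\big(-\tfrac12\rho(\eta,\eta')\big).$$

(i) The curvature of $A_i$ is bounded. Hence the holonomy of a geodesic triangle of diameter $t$ is within $Ct^2$ of the identity, where $C$ does not depend on the position of the triangle. This passes to the limit, so the curvature
$$\rho(v,w)+\tfrac14[\rho(\eta,v),\rho(\eta,w)]$$
of $A$ is bounded independently of $\eta\in\R^n$. Therefore $[\rho(\eta,v),\rho(\eta,w)]=0$. It follows that $[\rho(v_1,v_2),\rho(v_3,v_4)]$ is alternating in all four arguments, and so it is unchanged when the two pairs are exchanged. Being a bracket, it also changes sign. Thus it vanishes.

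(ii) We may assume $h_i(p_i)\to h$. Since $|Dh_i|\le C$ and $\epsilon_i\to0$, the limit $h$ is fixed by the holonomy $P(\eta,\eta')$ of each triangle with vertices $0,\eta,\eta'$. Hence $\rho\cdot h=0$.

(iii) Suppose not. Then, along a subsequence, $|\rho_i\cdot Dh_i|\ge\theta$ on sets $B_i$ of volume at least $\theta$, for some $\theta>0$. Fix measurable orthonormal frame fields on $B$, and a countable base $U_1,U_2,\dots$ of the unit ball in $\R^n$ consisting of balls. Choose $p\in B_i$ and $\eta_a\in U_a$ independently and uniformly at random. Put $\eta_0=0$ and $q_a=\exp_p(\epsilon_i\eta_a)$.

For $a\ne b$ the pair $(q_a,q_b)$ has density at most $C_{ab}\epsilon_i^{-n}$ and is supported on pairs at distance at most $2\epsilon_i$. Use polar coordinates around $q_a$ and the invariance of Liouville measure on the unit tangent bundle $UB$. The expected value of the integral of $|h_i''|$ over the segment $[q_a,q_b]$ is then at most
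$$C_{ab}'\,\epsilon_i\int_{UB}|D^2_{v,v}h_i|\,dv.$$
This tends to zero by Lemma~\ref{estimates}. By Markov's inequality and a diagonal argument, we can choose $p_i\in B_i$ and $\eta_a^i\in U_a$ so that these integrals tend to zero for all $a,b$.

Blow up at $p_i$. After passing to a subsequence, $\eta_a^i\to\eta_a$, and $Dh_i$ at $E_i(\eta_a^i)$ converges to a linear map $\alpha_a\co\R^n\to\mathcal C$. The points $\eta_a$ are dense in the unit ball, $\rho\cdot\alpha_0\ne0$, and
\begin{equation}\label{killing}
\alpha_b(\eta_b-\eta_a)=P(\eta_a,\eta_b)\,\alpha_a(\eta_b-\eta_a)\quad\text{for all }a,b.
\end{equation}
By (i), $\mathcal C\otimes\C$ is a sum of subspaces on which $\rho$ acts as $\sqrt{-1}\,\omega$ for a real $2$-form $\omega$. Project the $\alpha_a$ to one such subspace with $\omega\ne0$. After renumbering we may assume that $\eta_0,\dots,\eta_n$ are affinely independent and that the covectors $\omega(\eta_a,\cdot)$, $0\le a\le n$, are distinct.

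Let $\beta_a$ be the barycentric coordinates for these points, so that $\sum\beta_a(\eta)(\eta-\eta_a)=0$. Applying $\alpha_b$ and using~\eqref{killing}, we get
$$\sum_{a=0}^n e^{-\sqrt{-1}\,\omega(\eta_a,\eta)/2}\,\beta_a(\eta)\,\alpha_a(\eta-\eta_a)=0$$
for $\eta=\eta_b$, and hence for all $\eta$. Exponentials with distinct frequencies are linearly independent over the polynomials. So $\alpha_0$ has zero component in this subspace. Thus $\rho\cdot\alpha_0=0$, a contradiction.
\end{proof}

The negative term in~\eqref{soul} vanishes when $\sigma$ is perpendicular to the curvature. By Lemma~\ref{commute}, in the limit $\sigma$ may be rotated by the torus that the curvature generates, without changing $h(\sigma)$ or its derivative. The next lemma says that such rotations suffice to keep $\sigma$ perpendicular to the curvature for as long as we wish. It was suggested by the rigidity of zero levels of moment maps~\cite{EP}, but its proof is elementary.

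\begin{lem}\label{tori}
Let $T_1,\dots,T_s\subset G$ be tori with Lie algebras $\mathfrak t_j$. There are $\sigma_0,\dots,\sigma_s\in\Gamma$ such that $\sigma_j\in T_j\sigma_{j-1}$ and $\sigma_j\perp\mathfrak t_j$ for $j=1,\dots,s$.
\end{lem}
\begin{proof}
Fix a unit vector $e\in\R^k$, and define $\psi\co T_1\times\dots\times T_s\to S^{k-1}$ by $\psi(z_1,\dots,z_s)=z_1\cdots z_se$. Suppose $\psi$ is a submersion. Then it is a fiber bundle, and its composition with the universal covering of the torus is a fibration with contractible total space. The fiber is a manifold weakly equivalent to the loop space of $S^{k-1}$. This is impossible, since for $k\ge3$ that loop space has homology in infinitely many degrees.

So $\psi$ has a critical point $(z_1,\dots,z_s)$. Let $W$ be its image, and let $V\perp W$ be a unit vector orthogonal to the image of $d\psi$. Then $\sigma_0=W\wedge V$ is orthogonal to $\operatorname{Ad}(z_1\cdots z_{j-1})\mathfrak t_j=\operatorname{Ad}(z_1\cdots z_j)\mathfrak t_j$ for every $j$. Put $\sigma_j=(z_1\cdots z_j)^{-1}\sigma_0$.
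\end{proof}

Let $\Sigma\subset B$ be the closed set of points $p$ at which $\Theta(p)$ is the orbit of a $G$-fixed vector. We call it the {\it exceptional set}.

\begin{prop}\label{constant}
On $\Sigma$ the function $u$ vanishes and $F$ is constant.
\end{prop}
\begin{proof}
By Lemma~\ref{commute}(i), any limit of $Q_i(p)$, viewed as an endomorphism of $\so(k)$, has abelian image. If the limit is $G$-fixed, then its image is an ideal, and so it is zero. Thus $u=0$ on $\Sigma$.

Let $p,q\in\Sigma$, and let $\gamma$ be a unit speed $g$-geodesic with $\gamma(0)=p$ and $\gamma(d)=q$. Fix an integer $b>2d$ and divide $[-b,b]$ into intervals $[t_j,t_{j+1}]$ of length $b^{-2}$, where $j=1,\dots,s$. By Lemma~\ref{commute}(iii) and the invariance of Liouville measure, there are unit speed $g_i$-geodesics $\gamma_i\to\gamma$ such that $\rho_i\cdot Dh_i\to0$ at each of the points $\gamma_i(t_j)$.

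Use parallel frames along $\gamma_i$ and pass to a subsequence. Then $h_i(t)\to h(t)$ and $J_i(t)\to J(t)$ uniformly on $[-b,b]$, and also $\rho_i(t_j)\to\rho^j$ and $h_i'(t_j)\to\alpha^j$. By Lemma~\ref{commute}, the span of the values of $\rho^j$ exponentiates to a dense subgroup of a torus $T_j$ that fixes $h(t_j)$ and $\alpha^j$. Choose $\sigma_j$ as in Lemma~\ref{tori}, and define
$$\varphi(t)=h(t)(\sigma_j)\qquad\text{for }t\in[t_j,t_{j+1}].$$
This function is continuous because $T_j$ fixes $h(t_j)$.

For each $\sigma$ the functions $h_i(t)(\sigma)$ are uniformly semiconvex. Hence $\alpha^j(\sigma)$ lies between the left and right derivatives of $h(t)(\sigma)$ at $t_j$. It follows that
$$\varphi'(t_j-)\le\alpha^j(\sigma_{j-1})=\alpha^j(\sigma_j)\le\varphi'(t_j+).$$
Next, $\langle J(t_j),\sigma_j\rangle=0$, so the H\"older bound gives $|\langle J,\sigma_j\rangle|^2\le Cb^{-2}$ on $[t_j,t_{j+1}]$. By~\eqref{soul}, the function $\varphi(t)+Cb^{-2}t^2$ is therefore convex on $[-b,b]$. It is bounded independently of $b$, so its derivative is $O(1/b)$ on $[-b/2,b/2]$. Thus $\varphi(0)-\varphi(d)=O(1/b)$.

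Since $h(0)$ and $h(d)$ are scalar, $\binom k2\varphi(0)=F(p)$ and $\binom k2\varphi(d)=F(q)$. Now let $b\to\infty$.
\end{proof}

\section{The exceptional set}\label{sec: exceptional}

In this section distances and geodesics refer to $g$. Since $g$ is $C^2$, its exponential map is $C^1$. Fix a positive $\ell\le1$ smaller than half the injectivity radius.

We say that a compact set $K\subset B$ {\it has a normal sphere bundle} if there is a continuous subbundle $\zeta\subset TB|_K$, of positive and locally constant rank, such that $\exp v\notin K$ for all $v\in\zeta$ with $|v|=\ell/2$.

\begin{prop}\label{structure}
There are compact sets $Z,Z'\subset B$ with $\Sigma\subset Z\cup Z'$ such that
\begin{enumerate}[(i)]
\item the inclusion of some neighborhood of $Z'$ into $B$ is homotopic to a map into $B\setminus\Sigma$;
\item $Z$ deformation retracts onto a compact set $K$ that has a normal sphere bundle.
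\end{enumerate}
\end{prop}

The set $Z$ need not be convex, and the following lemma takes the place of convexity. Its proof begins with the coning argument of~\cite[\S1]{CG}.

\begin{lem}\label{star}
Let $K\subset A\subset B$, with $K$ compact. Suppose that for every $p\in K$ the set $A\cap B(p,\ell)$ has empty interior and is star-shaped with respect to $p$. Then $K$ has a normal sphere bundle.
\end{lem}
\begin{proof}
For $p\in K$ and $0<t\le1$, the contraction $q\mapsto\exp_p(t\exp_p^{-1}q)$ is a $C^1$ embedding that maps $A\cap B(p,\ell)$ into itself. Let $d(p)<n$ be the largest dimension of a $C^1$ submanifold contained in $A\cap B(p,\ell)$. By contracting, we find such submanifolds arbitrarily near $p$. Hence $d(p)=d(q)$ whenever $p,q\in K$ are at distance less than $\ell$.

Let $\mathcal P_p$ be the set of subspaces of $T_pB$ that are limits of tangent spaces $T_{p_j}X_j$, where $p_j\to p$ and $X_j\subset A$ is a $C^1$ submanifold of dimension $d(p)$. This set is closed and nonempty. Let $\Pi_p$ be the intersection of its members. It is a proper subspace of $T_pB$.

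Let $q\in K$ with $0<d(p,q)<\ell$, and let $P=\lim T_{p_j}X_j\in\mathcal P_p$. For large $j$ the geodesic from $q$ to $p_j$ is tangent to $X_j$. Otherwise the contractions towards $q$ would sweep out a submanifold of dimension $d(q)+1$ in $A\cap B(q,\ell)$. So $P$ contains $\exp_p^{-1}q$. As $P$ was arbitrary,
\begin{equation}\label{contain}
K\cap B(p,\ell)\subset\exp_p(\Pi_p\cap B(0,\ell)).
\end{equation}

In normal coordinates at $q$ the contractions towards $q$ are linear. Applying them to $X_j$ and letting $t\to0$, we see that $d(\exp_q^{-1})T_{p_j}X_j\in\mathcal P_q$. Let $\Lambda_{pq}$ be the differential of $\exp_q^{-1}$ at $p$. Letting $j\to\infty$ gives $\Lambda_{pq}P\in\mathcal P_q$, and hence $\Pi_q\subset\Lambda_{pq}\Pi_p$. Exchanging $p$ and $q$ shows that the dimensions agree, so $\Pi_q=\Lambda_{pq}\Pi_p$.

Since $\Lambda_{pq}$ is continuous in $q$, the spaces $\Pi_p$ form a continuous bundle over $K$. By~\eqref{contain} we may take $\zeta=\Pi^\perp$.
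\end{proof}

\begin{proof}[Proof of Proposition~\ref{structure}]
We may assume $\Sigma\ne\emptyset$. Subtract a constant from $F$ so that $F=0$ on $\Sigma$, which is possible by Proposition~\ref{constant}. Put
$$A=\{F=0\},\qquad Y=\{F=0,\ u=0\}\supset\Sigma.$$
Let $Z$ be the set of points of $Y$ at which $F$ has a local minimum, and let $Z'=Y\setminus Z$. The function $F$ is Lipschitz and satisfies $F''\ge-C$ along geodesics, so it is semiconvex in coordinate charts. In particular, its one-sided directional derivative $F'(p;v)$ exists, is convex in $v$, and is upper semicontinuous in $(p,v)$.

{\it Step 1: monotonicity.} Let $\gamma$ be a unit speed geodesic starting at $p\in Y$. Approximate it by $g_i$-geodesics from $p$. In parallel frames, a subsequence of $J_i$ converges weakly in $W^{1,2}([0,1])$ to some $J$, and $J(0)=0$ because $u(p)=0$. By~\eqref{trace}, $(F\circ\gamma)''\ge|J'|^2-|J|^2$ as distributions. For $0<t\le1$ the Poincar\'e inequality gives
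$$(F\circ\gamma)'(t-)-(F\circ\gamma)'(0+)\ge\int_0^t\big(|J'|^2-|J|^2\big)\ge0.$$
So if $F'(p;\cdot)\ge0$, then $F$ is nondecreasing along every radius of $B(p,\ell)$.

Consequently, for $p\in Y$ the conditions $p\in Z$, $F'(p;\cdot)\ge0$, and $F\ge0$ on $B(p,\ell)$ are equivalent. It follows that $Z$ is open and closed in $Y$, so $Z$ and $Z'$ are compact. It also follows that $A\cap B(p,\ell)$ is star-shaped with respect to $p$ for each $p\in Z$.

{\it Step 2: proof of (i).} At each point of $Z'$ some directional derivative of $F$ is negative. By semicontinuity, convexity and a partition of unity, there is a smooth vector field $v$ with $F'(p;v(p))<0$ near $Z'$. Its flow for a short time takes $Z'$, and hence a neighborhood of $Z'$, into $\{F<0\}\subset B\setminus\Sigma$.

{\it Step 3: the interior of $A$.} Test~\eqref{laplace} against a nonnegative smooth function supported in the interior of $A$ and pass to the limit, using $|\nabla|\rho_i||\le|D\rho_i|$. This shows that in the interior of $A$ the function $u$ is locally Lipschitz and $|\nabla u|\le Cu$.

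Let $p\in Z$, and let $q\in B(p,\ell)$ be an interior point of $A$. By Step~1 the segment from $p$ to $q$, except possibly for $p$, lies in the interior of $A$. Since $u(p)=0$, Gronwall's inequality gives $u(q)=0$. So the interior of $A\cap B(p,\ell)$ is contained in $Z$, and if it is nonempty then it accumulates at $p$.

Let $Z_1$ be the closure of the interior of $Z$, and let $Z_0=Z\setminus Z_1$. We have shown that $A\cap B(p,\ell)$ has empty interior for every $p\in Z_0$. In particular, the distance from $Z_0$ to $Z_1$ is at least $\ell$, so $Z_0$ is compact. By Lemma~\ref{star}, $Z_0$ has a normal sphere bundle.

{\it Step 4: the set $Z_1$.} A segment of length less than $\ell$ from a point of $Z$ to an interior point of $Z$ lies in $Z_1$. By approximation, so does every segment of length less than $\ell$ with both ends in $Z_1$. Thus $Z_1$ has finitely many components, and each is a locally convex domain.

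We claim that $Z_1\ne B$. Otherwise $u\equiv0$, so $\rho_i\to0$ uniformly. Then by~\eqref{soul} the bounded functions $h_i(\sigma)$ satisfy $h_i(\sigma)''\ge-o(1)$ on complete geodesics, and hence $Dh_i\to0$ uniformly. Now $h_i$ is asymptotically scalar at a point of $\Sigma$, and it vanishes on some normal plane. Therefore $h_i\to0$ uniformly, which contradicts~\eqref{normal}.

So each component of $Z_1$ is a compact, locally convex, nonnegatively curved domain with nonempty boundary. The distance to the boundary is concave, and the component deformation retracts onto the set where this distance is maximal. (See~\cite{CG,Sha}, or~\cite{Pet} for Alexandrov spaces, which covers $C^2$ metrics.)

Let $K_1$ be the union of these maximum sets. It has empty interior, and it contains every segment of length less than $\ell$ between two of its points. Lemma~\ref{star} with $A=K=K_1$ shows that $K_1$ has a normal sphere bundle. Since $K_1$ and $Z_0$ are at distance at least $\ell$, the set $K=Z_0\cup K_1$ satisfies (ii).
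\end{proof}

\section{The basic obstruction}\label{sec: basic}

From now on cohomology has rational coefficients unless stated otherwise. Classes that vanish outside a connected submanifold become divisible, on the submanifold, by the Euler class of its normal bundle. The next lemma turns this into a common factor in a polynomial ring.

\begin{lem}\label{factor}
Assume $(*_m)$ with $m\ge6M(2M+1)$ and $M\ge1$. If a compact set $K\subset B$ has a normal sphere bundle, then $x_1^M$ and $x_2^M$ do not both vanish on $B\setminus K$.
\end{lem}
\begin{proof}
Suppose they do. Extend $\zeta$ to a subbundle of $TB$ over an open neighborhood of $K$, so small that $\exp$ still maps its sphere bundle of radius $\ell/2$ into $B\setminus K$.

The class $x_1^M$ comes from $H^*(B,B\setminus K)$, and $\phi^*x_1^M\ne0$. By excision, there are a component $U$ of the neighborhood and a class $\alpha\in H^{2\delta M}(U,U\setminus K)$ such that
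$$A:=\phi^*j(\alpha)\ne0,$$
where $j$ is the multiplicative map $H^*(U,U\setminus K)\cong H^*(B,B\setminus(K\cap U))\to H^*(B)$.

For $w\in H^{even}(U)$ put $\tau(w)=\phi^*j(w\alpha)$. Since $j(w\alpha)j(w'\alpha)=j(\alpha)j(ww'\alpha)$, we have
\begin{equation}\label{tau}
\tau(w)\tau(w')=A\,\tau(ww'),\qquad \tau(x_a^{2M})=A\,\phi^*x_a^{2M}\quad(a=1,2).
\end{equation}
We regard classes on $CP^m\times CP^m$ as polynomials in two variables, which is legitimate up to polynomial degree $m$. The polynomial $A$ has degree at most $2M$.

We claim that $A$ divides $\tau(w)$ if $w$ is homogeneous of cohomological degree at most $8M$. Indeed, $\tau(w)$ then has polynomial degree at most $6M$. For $s=2M+1$, \eqref{tau} gives the identity of polynomials $\tau(w)^s=A^{s-1}\tau(w^s)$. An irreducible factor of $A$ has multiplicity $\mu<s$. So its multiplicity in $\tau(w)$ is at least $\mu(s-1)/s>\mu-1$, which proves the claim.

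The projection of the sphere bundle of $\zeta|_U$ is homotopic in $B$ to a map into $B\setminus K$. By the Gysin sequence, $x_a^M|_U$ is a multiple of the Euler class $e$ of $\zeta|_U$, taken with twisted coefficients if $\zeta|_U$ is not orientable. Squaring gives
$$x_a^{2M}|_U=e^2w_a\qquad(a=1,2),$$
where $e^2$ and $w_a$ are untwisted classes of even degree. The left side is nonzero by~\eqref{tau}, so these classes have degree at most $8M$. Using~\eqref{tau} again,
$$\frac{\tau(e^2)}A\cdot\frac{\tau(w_a)}A=\phi^*x_a^{2M}\qquad(a=1,2).$$
Thus $\tau(e^2)/A$ is a polynomial of degree $\operatorname{rank}\zeta|_U>0$ that divides powers of both $\phi^*x_1$ and $\phi^*x_2$. This contradicts $(*_m)$.
\end{proof}

Write $\mathcal W=\mathcal W^G\oplus\mathcal W'$, where $\mathcal W'$ has no nonzero fixed vector. By the slice theorem, the unit sphere of $\mathcal W'$ is covered by finitely many tubes around orbits. So $\mathcal W\setminus\mathcal W^G$ is covered by invariant open sets $O_1,\dots,O_r$ that admit equivariant maps $O_b\to G/H_b$, where each $H_b$ is a proper closed subgroup of $G$. We fix these data. They depend only on $k$.

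\begin{prop}\label{reduction}
Let $N\ge1$ and $M=2rN$, and assume $(*_m)$ with $m\ge6M(2M+1)$. Let $\mathcal G$ be as in Theorem~\ref{intro: thin}. Then there is a finite set $\mathcal L$ of compact polyhedra in $B$ with the following properties.
\begin{enumerate}[(i)]
\item On each $L\in\mathcal L$ at least one of $x_1^N$ and $x_2^N$ is nonzero.
\item Let $\xi$ be an oriented rank $k$ bundle realized over a metric in $\mathcal G$. Unless $(c_1(\xi),\dots,c_l(\xi))$ takes one of finitely many values, the structure group of $\xi|_L$ reduces to $H_b$ for some $L\in\mathcal L$ and some $b$.
\end{enumerate}
\end{prop}
\begin{proof}
Rescale so that $\sec\le1$ for all metrics in $\mathcal G$. Triangulate $B$. List as $L_1,L_2,\dots$ those subcomplexes of the iterated barycentric subdivisions that satisfy (i).

If the proposition fails, there are bundles $\xi_i$ realized over $g_i\in\mathcal G$, with pairwise distinct characteristic classes, such that $\xi_i$ reduces to no $H_b$ over any of $L_1,\dots,L_i$. These classes are integral, so Chern--Weil theory gives $\max|\Omega_i|\to\infty$. After passing to a subsequence, we are in the setting of sections~\ref{sec: large} and~\ref{sec: exceptional}.

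The open sets $V_b=\Theta^{-1}(O_b/G)$ cover $B\setminus\Sigma$. If $L\subset V_b$ is compact, then $\Theta_i(L)\subset O_b/G$ for large $i$. The section $(h_i,Q_i)$ and the map $O_b\to G/H_b$ then reduce $\xi_i|_L$ to $H_b$. Hence no $L_j$ lies in $V_b$. So for $a=1,2$ the class $x_a^N$ vanishes on every compact subset of $V_b$, and therefore on $V_b$.

It follows that $x_a^{rN}$ vanishes on $B\setminus\Sigma$. By Proposition~\ref{structure}(i) it also vanishes on a neighborhood of $Z'$. These two open sets cover $B\setminus Z$, so $x_a^M$ vanishes on $B\setminus Z$.

By Proposition~\ref{structure}(ii) and Poincar\'e--Lefschetz duality, the inclusion $B\setminus Z\to B\setminus K$ is a rational homology equivalence. Thus $x_1^M$ and $x_2^M$ both vanish on $B\setminus K$, contrary to Lemma~\ref{factor}.
\end{proof}

\section{Producing vector bundles that do not reduce}\label{sec: bundles}

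We first make sure that there are many bundles. The following lemma is of a standard kind; compare~\cite[\S4]{BK1} and the appendix of~\cite{BK2}.

\begin{lem}\label{exist}
Given $k\ge3$ and a finite complex $B$, there is an integer $\kappa>0$ such that a bundle of type $(x,a)$ exists for all $x\in H^{2\delta}(B,\Z)$ and all $a\in\kappa\Z^l$.
\end{lem}
\begin{proof}
The classes $c_j$ define a rational equivalence of simply connected spaces
$$BSO(k)\to\mathcal K=\prod_jK(\Z,2\delta d_j),$$
whose homotopy fiber has finite homotopy groups. For a prime $p$, the mod $p$ cohomology of $\mathcal K$ is generated by Steenrod operations on the fundamental classes. So the self-map of $\mathcal K$ given by multiplication by $p$ is zero on reduced mod $p$ cohomology. By induction on the order, reduced cohomology with coefficients in any finite abelian group is killed by multiplication by some positive integer.

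Killing the obstructions one at a time, we find $\kappa$ such that multiplication by $\kappa$ lifts through the Moore--Postnikov tower of $BSO(k)\to\mathcal K$ beyond the dimension of $B$. Now compose with the map $B\to\mathcal K$ given by the classes $(a_j/\kappa)x^{d_j}$.
\end{proof}

A subset of $\Q^l$ is {\it thin} if it lies in a finite union of proper subvarieties and of sets $\pi(X(\Q))$, where $X$ is an irreducible variety and $\pi\co X\to\mathbb A^l$ is dominant and generically finite of degree at least two. We need two facts from~\cite[Chapter~3]{Serre}.

\begin{itemize}
\item[(T1)] Let $P\in\Q[a_1,\dots,a_l][T]$ be monic of degree at least two in $T$ and irreducible over $\C$. For any number field $\mathbb F$, the set of $a\in\Q^l$ such that $P(a,T)$ has a root in $\mathbb F$ is thin.
\item[(T2)] (S.~D.~Cohen) A thin set contains $O(t^{l-1/2}\log t)$ points of $\Z^l$ of norm at most $t$.
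\end{itemize}

The number field will come from the next lemma. What matters is that the exponent in its hypothesis does not depend on the algebra.

\begin{lem}\label{roots}
Let $\mathcal A$ be a finite dimensional commutative $\Q$-algebra, let $d\ge2$, and let $v\in\mathcal A$ satisfy $v^{3d-2}\ne0$. Then there is a number field $\mathbb F$ with the following property. If $P=\sum_i b_iT^{d-i}\in\Q[T]$ is monic with $d$ distinct roots, and $\sum_ib_iv^iz^{d-i}=0$ for some $z\in\mathcal A$, then $P$ has a root in $\mathbb F$.
\end{lem}
\begin{proof}
Put $w=v^{d-1}$, and consider the affine variety
$$I=\{\varepsilon\in\mathcal A\otimes\C:\varepsilon^2=w\varepsilon\}.$$
A tangent vector $\dot\varepsilon$ to $I$ at $\varepsilon$ satisfies $(2\varepsilon-w)\dot\varepsilon=0$. Since $(2\varepsilon-w)^2=w^2$, we get $w^2\dot\varepsilon=0$. So $w^2\varepsilon$ is constant on each irreducible component of $I$, and the set $w^2I$ is finite. It is invariant under all automorphisms of $\C$. Hence it lies in $\mathcal A\otimes\mathbb F$ for some number field $\mathbb F$.

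Now let $\theta_1,\dots,\theta_d$ be the roots of $P$, so that $\prod_i(z-\theta_iv)=0$. Put
$$\varepsilon_j=\prod_{i\ne j}\frac{z-\theta_iv}{\theta_j-\theta_i}.$$
Then $z\varepsilon_j=\theta_jv\varepsilon_j$, and therefore $\varepsilon_j\in I$. Lagrange interpolation gives $\sum_j\varepsilon_j=w$. Since $vw^3\ne0$, there is $j$ with $vw^2\varepsilon_j\ne0$. In the equation
$$z\,w^2\varepsilon_j=\theta_j\,v\,w^2\varepsilon_j$$
both $zw^2\varepsilon_j$ and $vw^2\varepsilon_j$ lie in $\mathcal A\otimes\mathbb F$. Hence $\theta_j\in\mathbb F$.
\end{proof}

\begin{prop}\label{few}
For each proper closed subgroup $H\subset G$ there is $N(H)$ with the following property. Let $L$ be a compact polyhedron, and let $x\in H^{2\delta}(L)$ satisfy $x^{N(H)}\ne0$. Then the set of $a\in\Q^l$ such that some bundle of type $(x,a)$ over $L$ reduces to $H$ is thin.
\end{prop}
\begin{proof}
A reduction to $H$ gives a reduction to the identity component of $H$ over a covering of $L$ of degree $|\pi_0(H)|$. There are finitely many such coverings, and each induces an injection on rational cohomology. So we may assume that $H$ is connected.

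Let $\mathcal A=H^{even}(L)[y]/(y^\delta-x)$. Then $x^N\ne0$ implies $y^N\ne0$. For a bundle of type $(x,a)$, a polynomial $\Psi(c_1,\dots,c_l)$ of cohomological degree $2s$ takes the value $\Psi(a)y^s$.

Suppose first that $H$ has rank less than $l$. Comparing transcendence degrees, we find a nonzero homogeneous $\Psi$, say of degree $2s$, in the kernel of $H^*(BG)\to H^*(BH)$. Take $N(H)=s$. A reduction to $H$ then forces $\Psi(a)=0$.

Suppose now that $H$ has rank $l$. Then $H^*(BG)$ and $H^*(BH)$ are the invariants of the Weyl groups $W_G\supset W_H$ in one polynomial ring. We have $W_H\ne W_G$, since the index is the total Betti number of $G/H$. Choose a homogeneous $z\in H^{2s}(BH)$ that is not $W_G$-invariant, and let $d\ge2$ be the size of its orbit. The polynomial
$$P(c,T)=\prod_{z'\in W_Gz}(T-z')\in\Q[c_1,\dots,c_l][T]$$
is irreducible over $\C$, because $W_G$ permutes its distinct roots transitively.

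Take $N(H)=s(3d-2)$. Given a reduction to $H$, the class $z$ evaluates to an element of $\mathcal A$ that satisfies the equation in Lemma~\ref{roots}, for $P(a,T)$ and $v=y^s$. So either the discriminant of $P$ vanishes at $a$, or $P(a,T)$ has a root in a number field that depends only on $H$, $L$ and $x$. Both conditions define thin sets, the second by (T1).
\end{proof}

\section{Vector bundles that are not realized}\label{sec: proofs}

Let $N=\max_bN(H_b)$ and $M=2rN$, and define
$$m(k)=\max\{6M(2M+1),\ 2k\}.$$

\begin{proof}[Proof of Theorem~\ref{intro: thin}]
Take $\mathcal L$ from Proposition~\ref{reduction}. For $L\in\mathcal L$ the expression $(t_1x_1+t_2x_2)^N|_L$ is a nonzero vector-valued binary form in $(t_1,t_2)$, so it vanishes on finitely many lines. Let $x\ne0$ lie outside all these lines.

The classes $x^{d_j}$ are nonzero by $(*_m)$. So the exceptional values in Proposition~\ref{reduction}(ii) account for finitely many $a$. Every other realized bundle of type $(x,a)$ reduces to some $H_b$ over some $L\in\mathcal L$. By Proposition~\ref{few}, such $a$ lie in a finite union of thin sets.
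\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro: every}]
Apply Theorem~\ref{intro: thin} with $\mathcal G=\{g\}$, with $\phi$ the identity, and with $x_1,x_2$ the generators of $H^2$. By Lemma~\ref{exist} and (T2), for a suitable $x$ there are infinitely many $a$ such that bundles of type $(x,a)$ exist and none of them is realized over $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro: total}]
Let $B=CP^m\times CP^m$, let $x_1,x_2$ be the generators of $H^2(B,\Z)$, and fix $D$.

A soul as in the theorem is homotopy equivalent to $B$, so it has dimension $4m$ and nonzero Euler characteristic. The Chern--Gauss--Bonnet formula bounds its volume from below. By the Cheeger--Gromov compactness theorem with one derivative of curvature (see~\cite{HH}), any sequence of such souls has a subsequence that converges in $C^{2,\alpha}$ modulo diffeomorphisms. Hence there are finitely many manifolds $S$, each with a $C^2$-precompact set $\mathcal G_S$ of metrics, such that every soul in question is isometric to some $(S,g)$ with $g\in\mathcal G_S$.

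The only classes $x\in H^2(B,\Z)$ with $x^{m+1}=0$ are the multiples of $x_1$ and of $x_2$. So $H^*(B,\Z)$ has finitely many graded automorphisms, and homotopy equivalences $\phi\co B\to S$ induce finitely many maps $\phi^*$. For each pair $(S,\phi^*)$, identify $H^*(S)$ with $H^*(B)$ by $\phi^*$. Then $S$ satisfies $(*_m)$. Choose $x\ne0$ outside the lines that Theorem~\ref{intro: thin} excludes for any of these pairs.

Let $\xi$ be a bundle of type $(x,a)$ over $B$. Suppose that its total space has a metric as in the theorem, with soul $S$ and normal bundle $\nu$. Let $\phi\co B\to S$ be the zero section followed by the retraction onto $S$. As in~\cite[\S3]{BK1}, for a suitable orientation of $\nu$ we have
$$e(\nu)=e(\xi),\qquad p(\nu)=p(\xi)\,w,\qquad\text{where }w=p(TB)\,p(TS)^{-1}.$$
Write $w=1+w_1+w_2+\cdots$ with $w_j\in H^{4j}(B)$. This class depends only on $(S,\phi^*)$.

If $w_1=\dots=w_l=0$, then $\nu$ has type $(x,a)$, and $a$ lies in a thin set by Theorem~\ref{intro: thin}. Otherwise let $1\le j\le l$ be an index with $w_j\ne0$. Since $\nu$ has rank $k$,
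$$0=p_{l+j}(\nu)=p_l(\xi)w_j+p_{l-1}(\xi)w_{j+1}+\dots+w_{l+j}.$$
Here $p_l(\xi)$ equals $a_lx^{2l}$ or $a_l^2x^{2l}$, and no other term involves $a_l$. Also $x^{2l}w_j\ne0$, because $m\ge4l$. So $a$ lies in a proper subvariety.

In all cases $a$ lies in a thin set that depends only on $D$ and $x$. By Lemma~\ref{exist} and (T2), there are infinitely many bundles whose total spaces have no metric as in the theorem for this $D$. For each $D=1,2,\dots$ choose one such bundle $\xi_D$, not isomorphic to the earlier ones. Then $\xi_D$ has no such metric for any smaller diameter bound either, so the sequence has the required property.
\end{proof}

\begin{rmk}
If $k=3$, a proper connected closed subgroup of $G$ is trivial or a circle. In Proposition~\ref{few} the first case gives $a=0$, and in the second one may take $P=T^2-a$. A number field has only finitely many quadratic subfields. So the realized values of $a$ fall into finitely many square classes, as stated in the introduction.
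\end{rmk}

\end{document}
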